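\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{algorithmic}
\usepackage{algorithm}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs}
\usepackage{array}
\usepackage[hidelinks]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{defs}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Cmax}{C_{\max}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\first}{\mathrm{first}}
\newcommand{\last}{\mathrm{last}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\due}{\mathrm{due}}
\newcommand{\Mal}{\textup{(M)}}
\newcommand{\Seq}{\textup{(S)}}

\title{A $9/5$-Approximation for Precedence-Constrained Scheduling\\
on Any Fixed Number of Processors,\\ with an Extension to Malleable Tasks}
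\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider non-preemptive makespan minimization with precedence constraints and arbitrary processing times on a fixed number $m$ of identical processors. For sequential tasks this is the problem $Pm|prec|\Cmax$, for which Graham's ratio $2-1/m$ of 1966 has remained the best guarantee for every $m\ge3$. We give a deterministic $9/5$-approximation that runs in polynomial time for every fixed $m$. More precisely, the ratio is $1+(m-1)^2/(m(m-1)+\lfloor m^2/4\rfloor)+\varepsilon$, which is $3/2+\varepsilon$ for three processors. For malleable tasks the same algorithm has ratio $2m/(m+1)+\varepsilon$, provided only that no task does less work on several processors than on one. The best earlier ratio for all $m$, obtained with $m$ as part of the input, is $2.8027$ and needs convex work functions. We also prove that there is no polynomial-time approximation scheme for any $m\ge2$, even for sequential tasks of length $1$ or $2$, unless NP has randomized subexponential algorithms. Under this assumption, the approximation threshold of $Pm|prec|\Cmax$ is therefore bounded away from both $1$ and $2$, uniformly in $m$.
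\end{abstract}

\section{Introduction}\label{sec:intro}
A parallel computation can be described by a set of tasks and a partial order that records which tasks need the results of which others. A \emph{sequential} task occupies one processor. A \emph{malleable} task, also called moldable, is given a number of processors when it starts and keeps them until it ends; its duration depends on that number. We want to complete $n$ such tasks on $m$ identical processors as early as possible, without preemption.

When $m$ is part of the input, the factor $2$ is a barrier. List scheduling achieves $2-1/m$ for sequential tasks~\cite{Graham66}, and a variant of the Unique Games Conjecture excludes every constant below $2$~\cite{Svensson11}. The hard instances use more and more processors, however, whereas a given machine has a fixed number of them. The approximability of precedence-constrained scheduling heads the list of open problems of Schuurman and Woeginger~\cite{SW99}, and the case of fixed $m$ with arbitrary processing times was left open in~\cite{LR21,KLTY20}. Two questions are basic. Is there a constant below $2$ that can be achieved for every fixed $m$? Is there even a polynomial-time approximation scheme (PTAS)? We answer the first question positively and, under a standard complexity assumption, the second one negatively.

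\subsection{Previous work}
\textbf{Malleable tasks.} Lep\`ere, Trystram and Woeginger~\cite{LTW02} obtained the ratio $3+\sqrt5$ for monotone tasks, whose time does not increase and whose work does not decrease with the allotment. Jansen and Zhang improved it to $4.7306$~\cite{JZ06}, and Chen~\cite{Chen18} reported a ratio approaching $3.4143$. Smaller ratios are known when the work is also convex in the processing time~\cite{JZ12,CC13}. The starting point of the present paper is the speedup-aware rounding of Chen~\cite{Chen26}, which gives $3.0162$ for convex work and $2.9739$ for concave speedup. Concurrently, Jansen and Ohnesorge~\cite{JO26} reached $2.8027$ for convex work. These algorithms run in time polynomial in $m$. Chen also tabulates guarantees for individual values of $m$, none of them below $2$, and notes that the underlying linear program has integrality gap at least $2$ as $m$ grows. Approximation schemes exist for independent tasks when $m$ is fixed~\cite{JP02} and for orders of bounded width~\cite{GKM14}. With preemption, concave speedup admits the ratio $2+\varepsilon$~\cite{MP14}.

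\textbf{Unit processing times.} For sequential unit tasks and fixed $m$, Levey and Rothvoss~\cite{LR21} found a $(1+\varepsilon)$-approximation with superpolynomial running time, which was later made faster and simpler~\cite{Garg18,Li21,DW22}. Nederlof, Swennenhuis and W\c{e}grzycki~\cite{NSW25} gave a subexponential exact algorithm. Two recent preprints give exact polynomial algorithms, for $m=3$~\cite{OpenAI26} and for every fixed $m$~\cite{Jansen26}.

\textbf{Arbitrary processing times.} Here the problem is NP-hard for $m=2$ and lengths $1$ and $2$~\cite{Ullman75}. Coffman and Garey~\cite{CG93} proved that on two processors the optimum is at most $4/3$ times the preemptive optimum. For $m\ge3$ we know of no ratio better than Graham's. Kulkarni, Li, Tarnawski and Ye~\cite{KLTY20} extended the result of~\cite{LR21} to tasks that may be preempted but not migrated. For the non-preemptive problem they gave evidence that the Sherali--Adams hierarchy does not yield a PTAS. We are not aware of an earlier result that excludes a PTAS for fixed $m$.

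\subsection{Contributions}
The longest chain and the average load bound the optimum only within a factor $2-1/m$, so our analysis works directly with an optimal schedule. Table~\ref{tab:summary} summarizes the results.

\begin{itemize}
\item \textbf{Sequential tasks.} For every fixed $m\ge2$ and $\varepsilon>0$, the problem $Pm|prec|\Cmax$ can be approximated in polynomial time within $\rho_m+\varepsilon$, where
\[
\rho_m=1+\frac{(m-1)^2}{m(m-1)+\lfloor m^2/4\rfloor}<\frac95
\]
(Theorem~\ref{thm:main}). This improves on $2-1/m$ for every $m$.
\item \textbf{Malleable tasks.} The same algorithm has ratio $2m/(m+1)+\varepsilon$ for monotone malleable tasks, without any convexity assumption (Theorem~\ref{thm:main}).
\item \textbf{No approximation scheme.} Unless $\mathrm{NP}\subseteq\bigcap_{\xi>0}\mathrm{BPTIME}(2^{n^\xi})$, there is a constant $\gamma>0$ such that the ratio $1+\gamma$ is unattainable for every $m\ge2$. Under the Small Set Expansion Hypothesis, every ratio below $1+(m-1)/(10m)$ is NP-hard to achieve (Theorem~\ref{thm:hard}). Both statements hold for sequential tasks of length $1$ or $2$.
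\end{itemize}
The algorithm is of theoretical interest only, since the exponent of its running time is $2^{\mathrm{poly}(m/\varepsilon)}$.

\begin{table}[t]
\caption{Approximability for a fixed number $m$ of processors. The earlier algorithms, unlike ours, also run in polynomial time when $m$ is part of the input.}
\label{tab:summary}
\vspace{2mm}
\centering\small
\begin{tabular}{l>{\raggedright\arraybackslash}p{5.6cm}l}
\toprule
Setting & Earlier result & This paper\\
\midrule
Sequential tasks & $2-1/m$~\cite{Graham66}; for $m=2$ see~\cite{CG93} & $\rho_m+\varepsilon$, in particular $9/5$\\
Monotone tasks, convex work & $3.0162$~\cite{Chen26}; $2.8027$~\cite{JO26} & $2m/(m+1)+\varepsilon$\\
Monotone tasks & $4.7306$~\cite{JZ06}; $3.4143$ reported in~\cite{Chen18} & $2m/(m+1)+\varepsilon$\\
Lower bound & NP-hard to solve exactly~\cite{Ullman75} & no PTAS (conditional)\\
\bottomrule
\end{tabular}
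\end{table}

\textbf{Method.} The algorithm is a dynamic program over \emph{hulls}, the sets of tasks that lie between two small sets in the partial order. To analyze it, we cut an optimal schedule at the endpoints of a bounded number of large tasks. Each piece is then trimmed from both ends until a hull remains. The central observation is a dichotomy (Lemma~\ref{lem:cut}): either the end of a piece is essentially described by a few tasks, or a highly parallel set of tasks can be postponed to that end. In the second case we run the last part of the piece on half of the processors and the postponed tasks on the other half. This overlap is the saving over Graham's bound. Every error is charged to tasks that leave the recursion, so the depth of the recursion does not matter and descriptions of constant size suffice.

Several ingredients have earlier sources. Guessing a few tasks so that the others have short chains, and reinserting the others by earliest deadline, comes from~\cite{LR21,Li21,DW22}. Dynamic programs over sets given by few predecessors and successors appear in~\cite{NSW25,OpenAI26,Jansen26}. The large tasks are selected by region growing, in the spirit of~\cite{LR99}. The lower bound combines a frame of dummy tasks, as in~\cite{Ullman75,LRK78}, with Khot's quasi-random PCP~\cite{Khot06}, which was applied to a different scheduling problem in~\cite{AMS07}.

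\textbf{Organization.} Section~\ref{sec:model} fixes the model, and Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:potential} introduces the potential function and the parameters. Section~\ref{sec:describe} proves two lemmas on partial orders, which Section~\ref{sec:trim} uses to trim a schedule. Section~\ref{sec:bound} derives the approximation ratios, Section~\ref{sec:limits} proves the lower bounds, and Section~\ref{sec:conclusion} lists open questions.

\section{Model and Preliminaries}\label{sec:model}

\subsection{The scheduling problem}
The input consists of a set $V$ of $n$ tasks, a strict partial order $\prec$ on $V$, and rational processing times $p_j(l)>0$ for $j\in V$ and $1\le l\le m$, where $m\ge2$. Let $S\subseteq V$ and $k\le m$. A \emph{$k$-schedule} of $S$ gives each $j\in S$ an allotment $l_j$ and a start time $s_j\ge0$. The task holds $l_j$ processors during $[s_j,C_j)$, where $C_j=s_j+p_j(l_j)$. At most $k$ processors may be in use at any time, and $C_i\le s_j$ is required for all $i,j\in S$ with $i\prec j$. The least makespan $\max_jC_j$ of an $m$-schedule of $V$ is $\OPT$.

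In a given schedule, the \emph{work} of $j$ is $w_j=l_jp_j(l_j)$. The \emph{volume} of $j$ is $q_j=p_j(1)$; it does not depend on the schedule. For a set $X$ we write $w(X)$ and $q(X)$ for the total work and volume, and $\lambda(X)$ for the largest volume of a chain contained in $X$. Note that $\lambda(X\cup Y)\le\lambda(X)+\lambda(Y)$.

\subsection{Assumptions}
We treat two cases in parallel.
\begin{itemize}
\item[\Mal] \emph{Malleable tasks:} $l\,p_j(l)\ge p_j(1)$ for all $j$ and $l$.
\item[\Seq] \emph{Sequential tasks:} $p_j(l)=p_j(1)$ for all $j$ and $l$.
\end{itemize}
Every monotone task satisfies \Mal. Under \Seq\ additional processors are useless, and the problem is $Pm|prec|\Cmax$. In both cases, $w_j$ is at least the volume and at least the duration of $j$. For $k\ge2$ put $y(k)=1$ in case \Mal\ and $y(k)=\lfloor k/2\rfloor$ in case \Seq. The target ratio is
\begin{equation}\label{eq:rho}
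\rho=1+\frac{(m-1)^2}{m(m-1)+y(m)\,(m-y(m))}.
\end{equation}
It equals $2m/(m+1)$ in case \Mal\ and $\rho_m$ in case \Seq. Always $1<\rho<2$.

\subsection{Convex sets and hulls}
For $X\subseteq V$, let $\dn X$ consist of $X$ and all predecessors of its tasks, and let $\up X$ consist of $X$ and all successors. A subset $D\subseteq S$ is an \emph{ideal} of $S$ if $S\cap\dn D=D$, and a \emph{filter} of $S$ if $S\cap\up D=D$. A set $S$ is \emph{convex} if $i\prec j\prec i'$ and $i,i'\in S$ imply $j\in S$. Ideals and filters of a convex set are convex. We fix one topological order of $V$.

\begin{defs}[Hulls]
Let $K$ be an integer parameter. A \emph{hull} is a set $\up X\cap\dn Y$ with $|X|,|Y|\le K$. The family $\HH$ consists of all hulls and the set $V$.
\end{defs}

The family $\HH$ has at most $(n+1)^{2K}+1$ members, among them $\emptyset$, and all of them are convex. If $X$ and $Y$ lie in a convex set $S$, then so does $\up X\cap\dn Y$.

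\subsection{List scheduling}
By \emph{list scheduling} a set we mean giving each of its tasks one processor and starting a ready task whenever a processor is available. Only predecessors within the set are taken into account.

\begin{lem}[after Graham~\cite{Graham66}]\label{lem:list}
Let $F\subseteq V$ and $1\le y\le k$.
\begin{itemize}
\item[(a)] List scheduling of $F$ on $y$ processors ends by time $(q(F)+(y-1)\lambda(F))/y$.
\item[(b)] If $y$ of $k$ processors become available only at time $A$, list scheduling of $F$ ends by time $\max\{A,(yA+q(F))/k\}+\lambda(F)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $C$ be the last completion time. Start from a task that ends at $C$, and move repeatedly to a predecessor in $F$ that ends last. This gives a chain. At any time before $C$ at which no task of the chain runs, the next one is ready, so every available processor is busy. In (a) we obtain $yC\le q(F)+(y-1)\lambda(F)$. In (b), if $C>A$, we obtain $kC\le yA+q(F)+k\lambda(F)$.
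\end{proof}

\section{The Algorithm}\label{sec:alg}
The algorithm has two integer parameters $K$ and $R$, which are chosen in Section~\ref{sec:potential}. For every $S\in\HH$ and $1\le k\le m$ it stores a $k$-schedule of $S$. We denote its makespan by $A(S,k)$, with $A(\emptyset,k)=0$. Stored schedules are combined according to plans.

\begin{defs}[Plan]\label{def:plan}
A \emph{plan} for $(S,k)$ has \emph{slots} $1,\dots,r$ and partitions $S$ into a non-empty set $B$ of \emph{pinned} tasks, \emph{cores} $H_1,\dots,H_r\in\HH$, and \emph{bags} $F_1,\dots,F_r$. Cores and bags may be empty. Each slot $i$ has a number $y_i\in\{1,\dots,m\}$. Each $j\in B$ has an allotment $l_j$ and a range of slots $\first(j),\dots,\last(j)$. For $j\in H_i\cup F_i$ we put $\first(j)=\last(j)=i$. Let $k_i$ be $k$ minus the total allotment of the pinned tasks whose range contains $i$. We require:
\begin{itemize}
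\item[(P1)] $k_i\ge0$ for all $i$, and $y_i\le k_i$ whenever $H_i\cup F_i\ne\emptyset$.
\item[(P2)] If $j\prec j'$, then $\last(j)<\first(j')$, unless $j$ and $j'$ lie in the same core or in the same bag.
\end{itemize}
\end{defs}

A plan is \emph{executed} slot by slot. At the beginning of slot $i$ we start the pinned tasks with $\first(j)=i$, and we start the stored schedule of $H_i$ on $y_i$ of the $k_i$ free processors. The bag $F_i$ is list scheduled on the other $k_i-y_i$ free processors, and on all $k_i$ once $H_i$ is complete. The slot ends when $H_i$, $F_i$ and the pinned tasks with $\last(j)=i$ are complete. By (P1) and (P2), the result is a $k$-schedule of $S$.

The \emph{cost} of slot $i$ is $0$ if $H_i\cup F_i=\emptyset$, and otherwise
\begin{equation}\label{eq:cost}
\max\Big\{A(H_i,y_i),\ \frac{y_iA(H_i,y_i)+q(F_i)}{k_i}\Big\}.
\end{equation}
By Lemma~\ref{lem:list}(b), the time needed for $H_i\cup F_i$ is at most this cost plus $\lambda(F_i)$.

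There are too many possible bags to enumerate, so the algorithm guesses only their cardinalities. An \emph{outline} consists of all data of a plan except the bags, together with integers $n_1,\dots,n_r\in\{0,\dots,n\}$. It is \emph{filled} as follows. Let $M$ be the set of tasks of $S$ that are neither pinned nor in a core. For $j\in M$ define
\[
\rel(j)=1+\max\{\last(j'):j'\in S\setminus M,\ j'\prec j\},\qquad
\due(j)=\min\{\first(j'):j'\in S\setminus M,\ j\prec j'\}-1,
\]
where an empty maximum is $0$ and an empty minimum is $r+1$. Sort $M$ by $\due$, breaking ties by the topological order. For $i=1,\dots,r$, bag $i$ receives the first $n_i$ unassigned tasks with $\rel(j)\le i$. The outline is rejected if this is impossible or does not produce a plan.

\begin{algorithm}[h]
\caption{The dynamic program with parameters $K$ and $R$}\label{alg:dp}
\begin{algorithmic}[1]
\FOR{every non-empty $S\in\HH$ in order of increasing cardinality, and $k=1,\dots,m$}
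  \STATE store the list schedule of $S$ on $k$ processors
  \FOR{every outline for $(S,k)$ with at most $R$ slots and at most $R$ pinned tasks}
    \STATE fill the outline and, unless it is rejected, execute the resulting plan
    \STATE replace the stored schedule if the new one is shorter
  \ENDFOR
\ENDFOR
\STATE return the schedule stored for $(V,m)$
\end{algorithmic}
\end{algorithm}

Since $B\ne\emptyset$, every core is a proper subset of $S$, and its schedules are available when they are needed. Line~2 and Lemma~\ref{lem:list}(a) give
\begin{equation}\label{eq:fallback}
y\,A(H,y)\le q(H)+(y-1)\lambda(H)\qquad(H\in\HH,\ 1\le y\le m).
\end{equation}

\textbf{Running time.} For fixed $m$, $K$ and $R$ there are $n^{O(KR)}$ outlines, and each is processed in polynomial time. Every start time is a sum of processing times of distinct tasks, so all numbers have polynomial length.

The next lemma shows that little is lost by guessing only the cardinalities of the bags.

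\begin{lem}[Filling]\label{lem:fill}
Take a plan with bags $F_1,\dots,F_r$, and let $M$ be their union. There are numbers $n_1,\dots,n_r$ for which filling produces a plan with the same pinned tasks and cores, and with bags $F_i'$ such that $q(F'_i)\le q(F_i)+\lambda(M)$. When it is executed, the core and bag of each slot need at most the original cost of that slot plus $2\lambda(M)$.
\end{lem}
\begin{proof}
For $i=1,\dots,r$ choose the least $n_i$ that gives $q(F_i')\ge q(F_i)$. If there is none, take all unassigned tasks with $\rel(j)\le i$. A task of $M$ has volume at most $\lambda(M)$, which proves the volume bound. If $F_i$ is empty then so is $F_i'$, so (P1) is preserved.

We claim that every $j\in M$ is assigned by slot $\due(j)$. By (P2), each task of $F_i$ has $\rel\le i\le\due$. Suppose that $j$ is still unassigned after slot $d=\due(j)$. Call a slot $i\le d$ \emph{saturated} if, after it is filled, some task with $\rel\le i$ and $\due\le d$ is unassigned. Slot $d$ is saturated. Let $a,\dots,d$ be the maximal run of saturated slots that ends at $d$. For each slot $i$ of the run, $q(F_i')\ge q(F_i)$ and all tasks of $F_i'$ have $\due\le d$. These tasks and $j$ have $\rel\ge a$, because either $a=1$ or slot $a-1$ is not saturated. Hence $\{j\}\cup F'_a\cup\dots\cup F'_d\subseteq F_a\cup\dots\cup F_d$, although the left side has the larger volume. This proves the claim.

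Every task of $M$ therefore lands in a slot between its values $\rel$ and $\due$, which gives (P2) between $M$ and $S\setminus M$. If $j\prec j'$ both lie in $M$, then $\rel(j)\le\rel(j')$ and $\due(j)\le\due(j')$. So $j$ comes first in the list and is eligible whenever $j'$ is. It goes to the same bag as $j'$ or to an earlier one, and (P2) holds. Finally, each cost grows by at most $\lambda(M)$, and $\lambda(F_i')\le\lambda(M)$.
\end{proof}

\section{The Potential Function and the Parameters}\label{sec:potential}
Put $c_1=1$ and $c_k=(\rho-1)/(k-1)$ for $k\ge2$, so that $c_1\ge c_2\ge\dots\ge c_m>0$. Define
\[
\Phi_k(T,w)=\rho T-c_k\,(kT-w).
\]
We will show that a hull with a $k$-schedule of length $T$ and work $w$ is scheduled by the algorithm in time about $\Phi_k(T,w)$. Thus the allowance $\rho T$ is reduced in proportion to the idle area $kT-w$. The coefficient of $T$ is $\rho-1$ for $k=1$ and $1-c_k$ for $k\ge2$. Hence $\Phi_k$ is a linear function with positive coefficients.

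\begin{lem}[Overlap inequality]\label{lem:key}
Let $2\le k\le m$, $y=y(k)$, $z>0$ and $0\le\omega\le kz$. Then $g=z+(k-1)\omega/(ky)$ satisfies
\[
z\le g\le kz,\qquad \frac{\omega+(y-1)z}{y}\le g,\qquad g\le\Phi_k\big(z,\ \omega+(k-y)g\big).
\]
\end{lem}
\begin{proof}
The first two statements follow from $0\le\omega\le kz$ and $y\ge1$. For the third, scale so that $z=1$. Both sides are affine in $\omega$, so it suffices to check $\omega=0$ and $\omega=k$. For $\omega=0$ we have $g=1$, and the right side is $\rho-c_ky\ge\rho-c_k(k-1)=1$. For $\omega=k$ we have $g=(k+y-1)/y$, and the claim $g\le\rho+c_k(k-y)g$ rearranges to
\[
\frac1{\rho-1}\le\frac{k}{k-1}+\frac{y(k-y)}{(k-1)^2}.
\]
By~\eqref{eq:rho}, equality holds for $k=m$. It remains to see that the right side does not increase with $k$. This is clear in case \Mal. In case \Seq\ we have $y(k-y)=\lfloor k^2/4\rfloor$, and
\[
\frac{\lfloor(k+1)^2/4\rfloor}{k^2}\le\frac{(k+1)^2}{4k^2}\le\frac{k^2-1}{4(k-1)^2}\le\frac{\lfloor k^2/4\rfloor}{(k-1)^2}.\qedhere
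\]
\end{proof}

\begin{rem}[Why $9/5$]
Take sequential tasks that fill $k$ processors for time $z$. On $k/2$ processors, list scheduling finishes them within $3z$. In that time the other half can process the volume $3kz/2$ of unrelated tasks, which lowers the potential of the remaining instance by about $(\rho-1)\cdot3z/2$. The step is paid for if $\rho+\frac32(\rho-1)\ge3$, that is, if $\rho\ge9/5$.
\end{rem}

\textbf{Parameters.} Fix $0<\varepsilon<1$. We choose the following constants in the order given; they depend only on $m$ and $\varepsilon$.
\begin{itemize}
\item $\delta=\varepsilon/(9m)$, and $Q$ is the least positive integer with $(1+\delta/(2m^2))^Q\ge1/\delta$.
\item $\beta=\delta/(Qm)$, and $N=4^{i_0}$ for the least positive integer $i_0$ with $(1+\beta)^{i_0}>m(1+8i_0/\beta)$.
\item $R=3N(6Q+13)$, $\ \theta=\delta/(6N)$, $\ \eta=\delta^2/(8m^2R^2)$ and $K=\lceil8/\eta^2\rceil$.
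\end{itemize}
These values satisfy $KR=2^{\mathrm{poly}(m/\varepsilon)}$ and
\begin{equation}\label{eq:eta}
\eta\,(1+1/\theta)\le\frac{\delta}{2m^2},\qquad 2R\,(3m^2+R)\,\eta\le\delta.
\end{equation}

\section{Describing Sets by Few Tasks}\label{sec:describe}
Every set of tasks consists of an ideal with few generators and a remainder whose chains are short compared with the volume of \emph{that remainder}.

\begin{lem}[Cut lemma]\label{lem:cut}
Let $P>0$, and let $D$ be a set of tasks of volume at most $P$ each. There is a set $Y\subseteq D$ with $|Y|\le K$ such that $U=D\setminus\dn Y$ satisfies $\lambda(U)\le\eta\,(q(U)+P)$.
\end{lem}
\begin{proof}
Let $h(j)$ be the largest volume of a chain in $D$ whose first task is $j$, and let $U_x=\{j\in D:h(j)\le x\}$. Choose the largest real $x$ with
\[
2x\le\eta\,(q(U_x)+P).
\]
It exists because $q(U_x)$ is bounded and non-decreasing in $x$, and it is at least $\eta P/2$. Put $x'=2x+P$, so that $x<x'\le4x/\eta$. By the maximality of $x$,
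\[
q(U_{x'})<2x'/\eta\le8x/\eta^2.
\]
Take a maximal family of disjoint chains in $U_{x'}\setminus U_x$, each of volume more than $x$. It has fewer than $8/\eta^2$ members. Let $Y$ consist of their last tasks. Every task of $D\cap\dn Y$ has $h>x$, so $U_x\subseteq U$.

Now let $h(j)>2x$, and follow a chain of volume $h(j)$ in $D$ that starts at $j$. Along it, $h$ equals the volume of the remaining part of the chain, so it drops by at most $P$ per task and ends at a value at most $P$. The first task of the chain with $h\le x'$ therefore has $h>2x$. The tasks with $h\le x$ form a final part of volume at most $x$. So the part of the chain in $U_{x'}\setminus U_x$ has volume more than $x$. By maximality it meets a chain of the family, and hence $j\in\dn Y$. This shows $U\subseteq U_{2x}$, and $\lambda(U)\le2x\le\eta(q(U_x)+P)\le\eta(q(U)+P)$.
\end{proof}

We build plans from parts without pinned tasks. An \emph{arrangement} of a set $E$ on $k$ processors is a sequence of slots $(H_i,F_i,y_i)$ with $H_i\in\HH$ and $1\le y_i\le k$, whose cores and bags partition $E$ and satisfy (P2). Its \emph{cost} is the sum of the values~\eqref{eq:cost} with $k_i=k$. Its \emph{depth} is $\lambda(\bigcup_iF_i)$. Arrangements of disjoint sets can be concatenated if no task of a later set precedes a task of an earlier one. The costs then add up, and the depth is at most the sum of the depths.

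\begin{lem}[Blocks]\label{lem:block}
Let $1\le y\le k$, and let $Z$, $Z'$ and $F$ be disjoint. Suppose that $Z$ is convex, that no task of $Z$ is comparable with a task of $F$, and that no task of $Z'$ precedes a task of $Z\cup F$. Put $G=(q(Z\cup Z')+(y-1)\lambda(Z))/y$. Then $Z\cup Z'\cup F$ has an arrangement on $k$ processors with three slots, cost at most $\max\{G,(yG+q(F))/k\}$, and depth at most $\eta\,q(Z)+\lambda(Z'\cup F)$.
\end{lem}
\begin{proof}
Take a maximal family of disjoint chains in $Z$, each of volume more than $\eta\,q(Z)$. It has at most $1/\eta\le K$ members. Let $X$ and $Y$ be their first and last tasks. The hull $H=\up X\cap\dn Y$ lies in $Z$ and contains these chains, so $\lambda(Z\setminus H)\le\eta\,q(Z)$.

The first slot has only the bag $(Z\cap\dn Y)\setminus H$. The second has the core $H$ and the bag $F$. The third has only the bag $(Z\setminus\dn Y)\cup Z'$. All three use $y_i=y$. Since $Z\cap\dn Y$ is an ideal of $Z$ and $H$ is a filter of that ideal, the hypotheses give (P2). The depth bound is immediate. Put $A=A(H,y)$ and $q'=q(Z\setminus H)+q(Z')$. The cost is $q'/k+\max\{A,(yA+q(F))/k\}$, and $yA+q'\le yG$ by~\eqref{eq:fallback}. The cost bound follows because $y\le k$.
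\end{proof}

We call these three slots a \emph{block}. The case $y=1$, $Z'=F=\emptyset$ shows that every convex set $Z$ forms a \emph{serial block}, with cost at most $q(Z)$ and depth at most $\eta\,q(Z)$.

\section{Trimming One End of a Schedule}\label{sec:trim}
We now remove tasks from the end of a given schedule until the rest has few generators. The removed tasks are paid for by the decrease of the potential. The hypothesis of the lemma says that tasks near the end are small.

\begin{lem}[Trimming lemma]\label{lem:trim}
Let $2\le k\le m$, $P>0$ and $\pi\ge0$. Let $D$ be a convex set with a $k$-schedule in $[0,T]$ such that
\[
w_j\le\min\{P,\ \pi+\beta\,(T-C_j)\}\qquad\text{for all }j\in D.
\]
Then there are $Y\subseteq D$ with $|Y|\le K$ and $T'\in[0,T]$ with the following properties. All tasks of $D\cap\dn Y$ complete by time $T'$. The set $E=D\setminus\dn Y$ has an arrangement on $k$ processors with at most $3(Q+2)$ slots, with depth at most $\eta\,(3m^2w(E)+QP)$, and with cost at most
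\[
\Phi_k\big(T-T',w(E)\big)+4\delta\,w(E)+Qm\pi+\theta P.
\]
\end{lem}
\begin{proof}
Let $y=y(k)$. All times and works below refer to the given schedule.

\emph{Step 1: the rounds.} Start with $D_0=D$ and $t_0=T$. At the beginning of round $i=0,1,\dots$, the set $D_i$ is an ideal of $D$ whose tasks complete by time $t_i\ge0$. Put $v_i=w(D\setminus D_i)$. Lemma~\ref{lem:cut}, applied to $D_i$, gives a set $Y_i$ and a filter $U_i=D_i\setminus\dn Y_i$ of $D_i$. We stop if
\begin{equation}\label{eq:stop}
q(U_i)\le\delta v_i+\theta P.
\end{equation}
Otherwise we define
\[
z_i=\frac{q(U_i)}{2m^2},\qquad t_{i+1}=t_i-z_i,\qquad Z_i=\{j\in D_i:C_j>t_{i+1}\}.
\]
Here $t_{i+1}\ge0$, because $q(U_i)\le w(D_i)\le kt_i$. The set $Z_i$ is a filter of $D_i$. Since $q(U_i)>\theta P$, Lemma~\ref{lem:cut} and~\eqref{eq:eta} give
\begin{equation}\label{eq:shallow}
\lambda(U_i)\le\eta\,(2m^2z_i+P)\le\eta\,(1+1/\theta)\,q(U_i)\le\delta z_i.
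\end{equation}
Let $\omega_i\le kz_i$ be the work that $Z_i$ performs during $[t_{i+1},t_i]$, and let $g_i=z_i+(k-1)\omega_i/(ky)$ as in Lemma~\ref{lem:key}.

The tasks of $U_i\cap Z_i$ that start at or after $t_{i+1}$ have total volume at most $kz_i$. At most $k$ others run across $t_{i+1}$, and each of them has volume at most $z_i$ by~\eqref{eq:shallow}. Therefore
\[
q(U_i\setminus Z_i)\ge(2m^2-2k)z_i\ge(k-1)kz_i\ge(k-y)g_i.
\]
Let $F_i$ be the shortest suffix of $U_i\setminus Z_i$, in the topological order, with volume at least $(k-y)g_i$. Then
\begin{equation}\label{eq:F}
z_i\le(k-y)g_i\le q(F_i)\le(k-y)g_i+\delta z_i.
\end{equation}
The set $F_i$ is a filter of $U_i\setminus Z_i$, which is a filter of $D_i\setminus Z_i$. So $D_{i+1}=D_i\setminus(Z_i\cup F_i)$ is an ideal of $D$ whose tasks complete by $t_{i+1}$, and the next round can begin.

Every $F_i$ is non-empty, so the process stops in some round $s$. Put $Y=Y_s$ and $T'=t_s$. Then $D\cap\dn Y=D_s\setminus U_s$, and $E$ is the disjoint union of $U_s$ and the sets $Z_i\cup F_i$ with $i<s$. By~\eqref{eq:F},
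\begin{equation}\label{eq:sumz}
T-T'=\sum_{i<s}z_i\le w(E).
\end{equation}

\emph{Step 2: one block for each round.} We apply Lemma~\ref{lem:block} with $Z=Z_i\setminus U_i$, $Z'=Z_i\cap U_i$ and $F=F_i$. The set $Z$ is an ideal of $Z_i$ and hence convex. Since $Z_i$ is a filter of $D_i$, no task of $Z\cup Z'$ precedes a task of $F$. Since $U_i$ is a filter of $D_i$, no task of $Z'\cup F$ precedes a task of $Z$. So the hypotheses hold.

Put $\sigma=\pi+\beta\,w(E)$. Every task of $Z_i$ completes after $T'$, so by~\eqref{eq:sumz} its work is at most $\sigma$. At most $k$ tasks of $Z_i$ start before $t_{i+1}$, and therefore $q(Z_i)\le\omega_i+k\sigma$. If $y>1$, the tasks are sequential; as $Z_i$ runs within $[t_{i+1}-\sigma,t_i]$, we then have $\lambda(Z_i)\le z_i+\sigma$. Whether $y=1$ or $y>1$, the number $G$ of Lemma~\ref{lem:block} satisfies
\[
G\le\frac{\omega_i+(y-1)z_i}{y}+\frac{k+y-1}{y}\,\sigma\le g_i+m\sigma.
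\]
By~\eqref{eq:F}, the block costs at most $g_i+m\sigma+\delta z_i$. Moreover, $\omega_i+(k-y)g_i\le w(Z_i\cup F_i)$. By Lemma~\ref{lem:key}, the cost is therefore at most
\begin{equation}\label{eq:blockcost}
\Phi_k\big(z_i,w(Z_i\cup F_i)\big)+m\sigma+\delta z_i.
\end{equation}
By~\eqref{eq:shallow}, the depth of the block is at most $\eta\,(q(Z_i)+2m^2z_i+P)$.

\emph{Step 3: only the last $Q$ rounds need their own blocks.} For $i<s$ the test~\eqref{eq:stop} fails, so $v_{i+1}\ge v_i+z_i\ge(1+\delta/(2m^2))\,v_i$. Let $s_0=\max\{0,s-Q\}$. Then $v_{s_0}\le\delta v_s\le\delta\,w(E)$, by the choice of $Q$ if $s_0>0$ and because $v_0=0$ otherwise.

We concatenate a serial block for $U_s$, the blocks of the rounds $s-1,s-2,\dots,s_0$, and a serial block for $D\setminus D_{s_0}$. Both serial blocks exist, since filters of convex sets are convex. The order is admissible because every $D_i$ is an ideal. There are at most $Q+2$ blocks.

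The two serial blocks cost at most $2\delta\,w(E)+\theta P$ together. Now sum~\eqref{eq:blockcost} over the at most $Q$ other blocks. Since $\Phi_k$ is linear with positive coefficients, the first terms add up to at most $\Phi_k(T-T',w(E))$. The second terms contribute at most $Qm\sigma=Qm\pi+\delta\,w(E)$. The third terms contribute at most $\delta\,w(E)$ by~\eqref{eq:sumz}. This proves the cost bound. The depth is at most $\eta\,(q(E)+2m^2w(E)+QP)$, which proves the depth bound.
\end{proof}

\begin{rem}[The other end]\label{rem:mirror}
Reversing both time and the partial order preserves hulls, convexity and (P2). The proof uses the stored schedules only through~\eqref{eq:fallback}, whose right side is also unchanged. So the lemma has a mirror image. It assumes $w_j\le\min\{P,\pi+\beta s_j\}$, keeps a set $D\cap\up X$ with $X\subseteq D$ and $|X|\le K$, and arranges the other tasks with the same bounds.
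\end{rem}

\section{A Bound for Every Fixed Number of Processors}\label{sec:bound}
It remains to cut a schedule into pieces to which Lemma~\ref{lem:trim} applies. Consider a $k$-schedule of a non-empty convex set $S$ in $[0,T]$, and let $P=\max_{j\in S}w_j$. For $B\subseteq S$, the \emph{breakpoints} are $0$, $T$, and the start and completion times of the tasks of $B$. They divide $[0,T)$ into at most $2|B|+1$ half-open intervals $I_1,I_2,\dots$, which we call \emph{stages}.

Let $S_\nu$ be the set of tasks outside $B$ that start in $I_\nu$. A task of $S_\nu$ is \emph{marginal} if its execution interval has distance at most $P/\beta$ from an endpoint of $I_\nu$. Let $\pi_\nu$ be the largest work of a marginal task of $S_\nu$, or $0$ if there is none.

\begin{lem}[Choice of the pinned tasks]\label{lem:pin}
There is a set $B\subseteq S$ with $|B|\le N$, $w(B)\ge P$ and $\sum_\nu\pi_\nu\le\beta\,w(B)$.
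\end{lem}
\begin{proof}
Begin with $B=\{j^*\}$, where $w_{j^*}=P$. While $\sum_\nu\pi_\nu>\beta\,w(B)$, add to $B$ one marginal task of work $\pi_\nu$ from every stage with $\pi_\nu>0$, and recompute the stages. An iteration multiplies $w(B)$ by more than $1+\beta$ and $|B|$ by at most $4$.

An added task runs entirely within distance $P/\beta+P\le2P/\beta$ of an earlier breakpoint. After $i$ iterations, all tasks of $B$ thus run within distance $2iP/\beta$ of $\{0,T\}\cup[s_{j^*},C_{j^*}]$. This part of $[0,T]$ has length at most $(1+8i/\beta)P$. Hence
\[
(1+\beta)^iP\le w(B)\le m\,(1+8i/\beta)P.
\]
This fails for $i=i_0$, so the process stops earlier, with $|B|\le4^{i_0}=N$.
\end{proof}

\begin{prop}[The invariant]\label{prop:inv}
If $S\in\HH$ has a $k$-schedule in $[0,T]$ with total work $w(S)$, where $1\le k\le m$, then
\[
A(S,k)\le\Phi_k\big(T,w(S)\big)+9\delta\,w(S).
\]
\end{prop}
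\begin{proof}
We use induction on $|S|$; the case $S=\emptyset$ is trivial. Take $B$ from Lemma~\ref{lem:pin}. There are at most $3N$ stages. Let $\kappa_\nu$ be $k$ minus the number of processors that $B$ uses during $I_\nu$, and let $T_\nu=|I_\nu|+\pi_\nu$.

\emph{Step 1: the stages as separate instances.} Each $S_\nu$ is convex. Indeed, a task that lies between two tasks of $S_\nu$ in the partial order belongs to $S$ and starts in the interior of $I_\nu$, so it is not in $B$.

A task of $S_\nu$ that runs beyond $I_\nu$ is marginal and lasts at most $\pi_\nu$. All such tasks are already running just before $I_\nu$ ends. After a shift in time, the given schedule therefore induces a $\kappa_\nu$-schedule of $S_\nu$ in $[0,T_\nu]$. A marginal task has work at most $\pi_\nu$. Any other task has work at most $P$ and distance more than $P/\beta$ from both $0$ and $T_\nu$. So in the shifted schedule
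\begin{equation}\label{eq:small}
w_j\le\pi_\nu+\beta\min\{s_j,\ T_\nu-C_j\}\qquad(j\in S_\nu).
\end{equation}

\emph{Step 2: dividing the potential.} Define
\[
\Psi_\nu=\rho T_\nu-c_k\big(\kappa_\nu T_\nu-w(S_\nu)\big).
\]
These numbers have three properties.
\begin{itemize}
\item[(i)] If $\kappa_\nu\ge1$, then $\Psi_\nu\ge\Phi_{\kappa_\nu}(T_\nu,w(S_\nu))$, because $w(S_\nu)\le\kappa_\nu T_\nu$ and $c_k\le c_{\kappa_\nu}$.
\item[(ii)] If a task of $B$ runs during $I_\nu$, then $\kappa_\nu\le k-1$, and so $\Psi_\nu\ge(\rho-c_k(k-1))T_\nu\ge|I_\nu|$.
\item[(iii)] $\sum_\nu\Psi_\nu\le\Phi_k(T,w(S))+2\sum_\nu\pi_\nu$, because $\sum_\nu\kappa_\nu|I_\nu|=kT-w(B)$ and $\rho<2$.
\end{itemize}

\emph{Step 3: the slots of a stage.} Suppose that $\kappa_\nu\ge2$. By~\eqref{eq:small}, we can apply Lemma~\ref{lem:trim} to $S_\nu$ on $\kappa_\nu$ processors, and then its mirror image to the remaining set $S_\nu\cap\dn Y$ in the remaining interval. What is left is $S_\nu\cap\dn Y\cap\up X$. Since $X,Y\subseteq S_\nu$ and $S_\nu$ is convex, this is the hull $L_\nu=\up X\cap\dn Y$.

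Between the two arrangements we put a slot with core $L_\nu$ on all $\kappa_\nu$ processors and an empty bag. Its cost is $A(L_\nu,\kappa_\nu)$. As $L_\nu$ is a proper subset of $S$, the induction hypothesis applies to it in the twice shortened interval. The three time intervals have total length $T_\nu$, and the three sets partition $S_\nu$. By linearity and (i), we obtain at most $6Q+13$ slots with total cost at most
\begin{equation}\label{eq:stage}
\Gamma_\nu=\Psi_\nu+9\delta\,w(L_\nu)+4\delta\,w(S_\nu\setminus L_\nu)+2Qm\pi_\nu+2\theta P
\end{equation}
and depth at most $\eta\,(3m^2w(S_\nu\setminus L_\nu)+2QP)$.

If $\kappa_\nu=1$, we use a serial block, whose cost is at most $q(S_\nu)\le\Phi_1(T_\nu,w(S_\nu))\le\Psi_\nu$. If $\kappa_\nu=0$, then $S_\nu=\emptyset$ and we use one empty slot. In these two cases the same bounds hold with $L_\nu=\emptyset$.

\emph{Step 4: the plan.} Concatenate the slots of all stages; there are at most $R$ of them. Each $j\in B$ keeps its allotment, and its range consists of all slots of the stages during which it runs. Then (P1) holds. Condition (P2) holds inside each $S_\nu$ by construction, and for all other pairs because the given schedule respects $\prec$.

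Let $M$ be the union of the bags. Let $w'=w(S)-\sum_\nu w(L_\nu)$ be the work that is not passed to the induction hypothesis, so that $w'\ge w(B)\ge P$. Summing the depths gives
\[
\lambda(M)\le\eta\,(3m^2w'+6NQP)\le\eta\,(3m^2+R)\,w',
\]
and hence $2R\lambda(M)\le\delta w'$ by~\eqref{eq:eta}.

\emph{Step 5: the makespan.} The algorithm executes the plan that Lemma~\ref{lem:fill} derives from ours. Let stage $\nu$ have $r_\nu$ slots, and put $\Gamma'_\nu=\Gamma_\nu+2r_\nu\lambda(M)$. We show by induction on $\nu$ that the last slot of stage $\nu$ ends by time $\Gamma'_1+\dots+\Gamma'_\nu$. Only the last slot of a stage can wait for a pinned task. So by Lemma~\ref{lem:fill} the cores and bags of the stage are complete within time $\Gamma'_\nu$ of its beginning. A pinned task that covers the stages $\mu,\dots,\nu$ starts by time $\Gamma'_1+\dots+\Gamma'_{\mu-1}$. Its duration is $|I_\mu|+\dots+|I_\nu|$, which is at most $\Gamma'_\mu+\dots+\Gamma'_\nu$ by (ii). This completes the induction on $\nu$.

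Using~\eqref{eq:stage} and (iii), we conclude that
\[
A(S,k)\le\Phi_k(T,w(S))+9\delta\,(w(S)-w')+4\delta w'+(2Qm+2)\sum_\nu\pi_\nu+6N\theta P+2R\lambda(M).
\]
By Lemma~\ref{lem:pin}, $(2Qm+2)\sum_\nu\pi_\nu\le3Qm\beta\,w(B)\le3\delta w'$. Each of the last two terms is at most $\delta w'$. So the last four terms total at most $9\delta w'$, and the claim follows.
\end{proof}

\begin{thm}[Main theorem]\label{thm:main}
For every fixed $m\ge2$ and $\varepsilon>0$, Algorithm~\ref{alg:dp} runs in polynomial time and has approximation ratio at most
\[
1+\frac{(m-1)^2}{m(m-1)+\lfloor m^2/4\rfloor}+\varepsilon\quad\text{under \Seq},
\qquad\qquad\frac{2m}{m+1}+\varepsilon\quad\text{under \Mal}.
\]
In particular, $Pm|prec|\Cmax$ has a polynomial-time $9/5$-approximation for every fixed $m$.
\end{thm}
\begin{proof}
We may assume $\varepsilon<1$. Apply Proposition~\ref{prop:inv} to an optimal schedule of $V$. Its work is at most $m\,\OPT$, so
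\[
A(V,m)\le\rho\,\OPT+9\delta m\,\OPT=(\rho+\varepsilon)\,\OPT.
\]
For the last statement, $m(m-1)+\lfloor m^2/4\rfloor>\frac54(m-1)^2$ gives $\rho_m<9/5$, and we take $\varepsilon=9/5-\rho_m$.
\end{proof}

Table~\ref{tab:finite} evaluates the two bounds for several values of $m$.

\begin{table}[t]
\caption{Ratios for individual values of $m$, without the term $\varepsilon$. The third row is row (I$^*$) of the corresponding table in~\cite{Chen26}. The bound $2.8027$ of~\cite{JO26} holds in the same model for every $m$.}
\label{tab:finite}
\vspace{2mm}
\centering\small
\begin{tabular}{lcccccc}
\toprule
 & $m=2$ & $m=4$ & $m=8$ & $m=16$ & $m=32$ & $m\to\infty$\\
\midrule
Sequential~\cite{Graham66} & 1.5000 & 1.7500 & 1.8750 & 1.9375 & 1.9688 & 2\\
Sequential, Theorem~\ref{thm:main} & 1.3333 & 1.5625 & 1.6806 & 1.7401 & 1.7700 & 1.8\\
\midrule
Malleable, convex work~\cite{Chen26} & 2.0000 & 2.3496 & 2.6882 & 2.8259 & 2.9465 & 3.0162\\
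Malleable, Theorem~\ref{thm:main} & 1.3333 & 1.6000 & 1.7778 & 1.8824 & 1.9394 & 2\\
\bottomrule
\end{tabular}
\end{table}

\section{Limits of Approximation}\label{sec:limits}
We now show that the ratios of Theorem~\ref{thm:main} cannot be brought arbitrarily close to $1$. All tasks in this section are sequential. Such tasks are monotone and have concave speedup, so the lower bounds also apply to the malleable models of Table~\ref{tab:summary}.

For a hypergraph, possibly with repeated edges, let $f(\alpha)$ be the largest fraction of the edges that is contained in a set of at most a fraction $\alpha$ of the vertices. We use two published results.

\begin{fact}[Khot~\cite{Khot06}]\label{fact:khot}
For every $\xi>0$ there are an integer $d$ and a randomized reduction that maps a SAT instance of size $n$, in time $2^{O(n^\xi)}$, to a hypergraph with edges of size at most $d$. With bounded error probability, $f(1/2)\ge\frac74\,2^{-d}$ if the instance is satisfiable, and $f(1/2)\le\frac54\,2^{-d}$ if it is not.
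\end{fact}

This is the quasi-random PCP, with the proof bits as vertices and the query sets as edges. Its bounds are $(1-O(1/d))2^{1-d}$ and $2^{-d}+2^{-20d}$, and we take $d$ large.

\begin{fact}[Manurangsi~{\cite[Section~4]{Man18}}]\label{fact:sse}
Assume the Small Set Expansion Hypothesis~\cite{RS10}, and let $\zeta>0$. Given a bipartite graph with $n$ vertices on each side, it is NP-hard to distinguish whether it contains $K_{(1/2-\zeta)n,(1/2-\zeta)n}$ or contains no $K_{\zeta n,\zeta n}$.
\end{fact}

Replacing every vertex by the same number of twins does not change $f$, if each edge receives all twins of its vertices. Neither does repeating every edge equally often. So we may assume that the hypergraph has $2n_0$ vertices and $n_0$ edges, with $n_0$ as large as we wish.

\begin{lem}[Reduction]\label{lem:reduction}
Let $m\ge2$. Given a hypergraph with $2n_0$ vertices and $n_0$ edges, and integers $1\le a\le2n_0$ and $0\le b\le n_0$, one can construct in polynomial time an instance with task lengths $1$ and $2$ that has the following properties, where $T=6n_0-a+1$.
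\begin{itemize}
\item[(a)] If some $a$ vertices contain at least $b$ edges, then $\OPT=T$.
\item[(b)] If $\OPT\le T+(1-1/m)x$, then some set of at most $a+2x$ vertices contains at least $b-x$ edges.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Construction.} Each vertex gives $m-1$ \emph{vertex tasks} of length $1$, and each edge gives $m-1$ \emph{edge tasks} of length $2$. The tasks of a vertex precede the tasks of all edges that contain it. Independently of these there is a \emph{frame}, a sequence of layers in which each layer precedes the next. A layer is either a \emph{gate}, which is one unit task, or a \emph{wall}, which consists of $m$ unit tasks. The frame begins with $a+2b$ \emph{early} gates. Then come $2n_0-a$ \emph{middle} gates, each preceded by a wall. One more wall and $2(n_0-b)$ \emph{late} gates follow. There are $T$ layers, of which $4n_0$ are gates. The vertex and edge tasks have volume $4n_0(m-1)$, so the total volume is $mT$.

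(a) Run one layer per time unit. Beside the early gates run the tasks of the $a$ vertices, and then those of $b$ edges contained in them. Run the other vertex tasks beside the middle gates, and the other edge tasks beside the late gates.

(b) Take an optimal schedule with one processor per task, and measure volume and idle area in units of $m-1$. The total idle area is at most $x$. While a gate runs, no other frame task does. So the area beside the gates is $4n_0$, exactly the volume of the vertex and edge tasks. It follows that at most $x$ of this volume is processed while no gate runs.

Because of the walls, no gate runs in the time unit before a middle gate or in the time unit after it. An edge task that overlaps a middle gate either covers one of these two units, or lies inside the union of the gate and the two units. In both cases it spends at least half of its time outside all gates. So the volume of edge tasks processed beside middle gates is at most $x$.

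Let $x_1$ and $x_2$ be the idle areas beside the early and the middle gates, so that $x_1+x_2\le x$. Let $t$ be the completion time of the last early gate. The volume of vertex tasks processed beside the middle gates is at least $2n_0-a-x_2-x$. The volume of vertex tasks processed before $t$ is therefore at most $a+x_2+x\le a+2x$. Hence the volume of edge tasks processed before $t$ is at least
\[
(a+2b-x_1)-(a+x_2+x)\ge2(b-x).
\]
So at least $b-x$ edges have a task that starts before $t$. All tasks of their vertices are complete by time $t$, and there are at most $a+2x$ such vertices.
\end{proof}

\begin{thm}[No approximation scheme]\label{thm:hard}
Consider $Pm|prec,\,p_j\in\{1,2\}|\Cmax$.
\begin{itemize}
\item[(a)] Unless $\mathrm{NP}\subseteq\bigcap_{\xi>0}\mathrm{BPTIME}(2^{n^\xi})$, there is a constant $\gamma>0$ such that for no $m\ge2$ does the problem have a polynomial-time $(1+\gamma)$-approximation.
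\item[(b)] Under the Small Set Expansion Hypothesis, for every $m\ge2$ it is NP-hard to approximate the problem within any constant smaller than $1+(m-1)/(10m)$.
\end{itemize}
\end{thm}
\begin{proof}
(a) By the assumption there is a $\xi>0$ such that SAT has no randomized algorithm with running time $2^{O(n^\xi)}$. Take $d$ from Fact~\ref{fact:khot}, and put $\gamma=2^{-d}/(100d)$. Apply Lemma~\ref{lem:reduction} with $a=n_0$ and $b=\lceil\frac74\,2^{-d}n_0\rceil$. For a satisfiable instance, $\OPT=T$.

Conversely, suppose that $\OPT\le(1+\gamma)T$. Since $T\le6n_0$, Lemma~\ref{lem:reduction}(b) applies with $x=12\gamma n_0$ and gives
\[
f(1/2+12\gamma)\ge\tfrac74\,2^{-d}-12\gamma.
\]
Take a set that witnesses this in the hypergraph of Fact~\ref{fact:khot}, before twins are introduced. Delete random vertices from the set until it has at most half of all vertices. Each vertex is deleted with probability at most $24\gamma$, so the expected loss is at most a fraction $24d\gamma$ of the edges. Thus $f(1/2)\ge\frac74\,2^{-d}-36d\gamma>\frac54\,2^{-d}$, which excludes the unsatisfiable case. A polynomial-time $(1+\gamma)$-approximation would therefore decide SAT in randomized time $2^{O(n^\xi)}$.

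(b) Given the graph of Fact~\ref{fact:sse}, take its left side as the vertex set. Each right vertex gives an edge, consisting of its non-neighbors on the left. In the first case $f(1/2+\zeta)\ge1/2-\zeta$, and in the second $f(1-\zeta)<\zeta$. Apply Lemma~\ref{lem:reduction} with $a=\lfloor(1+2\zeta)n_0\rfloor$ and $b=\lceil(1/2-\zeta)n_0\rceil$. In the first case $\OPT=T\le5n_0+1$. In the second case, part (b) of the lemma with $x=(1/2-2\zeta)n_0$ shows that $\OPT>T+(1-1/m)(1/2-2\zeta)n_0$. Choosing $\zeta$ small and $n_0$ large proves the claim.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}
For every fixed number of processors, precedence-constrained scheduling of sequential tasks can be approximated within $9/5$, and that of monotone malleable tasks within a factor below $2$. Under the assumption of Theorem~\ref{thm:hard}(a), neither problem has a PTAS for any $m\ge2$. In particular, the results for unit tasks do not extend to two task lengths, even as approximation schemes.

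Several questions remain. The exact threshold is unknown for every $m\ge2$; under the Small Set Expansion Hypothesis and $\mathrm{P}\ne\mathrm{NP}$, it lies between $21/20$ and $4/3$ for two processors. We have not derived Theorem~\ref{thm:hard}(a) from $\mathrm{P}\ne\mathrm{NP}$ alone. We also do not know whether $9/5$ is attainable for malleable tasks; the only use of \Seq\ is the chain bound in Step~2 of Lemma~\ref{lem:trim}. Finally, it would be interesting to achieve a constant below $2$ with a running time whose exponent does not depend on $m$.

\end{document}
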